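\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Vietoris--Rips Laplacians and the Rumin spectrum]
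{Vietoris--Rips Laplacians of contact manifolds and the spectrum of the Rumin complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the small-scale limit of the Hodge Laplacians of Vietoris--Rips complexes on closed contact sub-Riemannian manifolds. Their rescaled eigenvalues converge to those of the Rumin complex. At scale $\rho$ the eigenvalues have order $\rho^2$, except in the middle degree, where they have order $\rho^4$ and the limit is an operator of order four. For the Carnot--Carath\'eodory distance this recovers the whole Rumin spectrum in dimension three. In all dimensions and degrees we prove the result for distances of Kor\'anyi type, and for the persistent Laplacians of the Carnot--Carath\'eodory distance. It also holds for finite random samples.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A distance and a measure suffice to define a Laplacian at a scale $\rho>0$. On a closed Riemannian manifold, the spectra of the resulting graph Laplacians converge to the Laplace--Beltrami spectrum, see e.g.\ \cite{BIK}. Bartholdi, Schick, N.~Smale and S.~Smale \cite{BSSS} developed such a theory in all degrees, replacing differential forms by Alexander--Spanier cochains on tuples of nearby points. Their aim was a Hodge theory for spaces that are not Riemannian. They asked when its cohomology is the classical one, and proved that this is so for Riemannian manifolds. The analytic side of the problem is to decide whether the Laplacians have a limit as $\rho\to0$, and to find it.

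The present paper treats both questions for contact sub-Riemannian manifolds, the basic examples of spaces with non-Euclidean tangent cones. For functions, Lebeau and Michel \cite{LM} proved the spectral convergence of closely related averaging operators to a sub-Laplacian. In positive degrees, the work on spectra and energies that we know of is Riemannian: see \cite{DP} for triangulations, \cite{Man} for bounds by \v Cech complexes, and \cite{LW,LeM} for cochains on samples. The natural candidate for the limit on a contact manifold is the complex of Rumin \cite{R1}. Gromov \cite{Gr} studied both this complex and Alexander--Spanier cochains in his program of recovering the infinitesimal structure from the distance. On Carnot groups, Pansu and Rumin \cite{PR} compared it with simplicial cochains up to bounded factors. Following Ge \cite{Ge}, Rumin \cite{R2} obtained its spectrum as a limit of Riemannian Hodge spectra, see also \cite{AQ}. That approximation uses the smooth structure. Ours uses only the distance and the measure.

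\medskip
Let $M$ be a closed connected manifold of dimension $2n+1\ge3$, with a contact form $\theta$ and a smooth positive measure $\mu$. Put $H=\ker\theta$ and $Q=2n+2$. We write $|xy|$ for the Carnot--Carath\'eodory distance of a smooth metric on $H$. More generally, $|xy|$ may be any \emph{gauge}, that is, a symmetric function with a homogeneous left-invariant blow-up at every point (Definition \ref{d:gauge}). A gauge is \emph{strictly convex} if the unit balls of these blow-ups are strictly convex. Distances of Kor\'anyi type are examples.

Fix a scale $\rho>0$. For $s>0$, let $U^j(s)\subset M^{j+1}$ be the set of tuples whose pairwise distances are less than $s\rho$. Let $C^j(s)$ be the space of alternating $L^2$ functions on $U^j(s)$, with the norm
\begin{equation}\label{e:norm}
 \|c\|_s^2=\frac{\rho^{-Qj}}{(j+1)!}\int_{U^j(s)}c^2\,d\mu^{j+1}
\end{equation}
and the coboundary $\delta c(x_0,\dots,x_{j+1})=\sum_a(-1)^ac(x_0,\dots,x_{a-1},x_{a+1},\dots,x_{j+1})$. Now fix a degree $k$ and a number $\La\ge1$. For $c\in C^k(\La)$, set
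$$
 \|c\|_*=\inf\big\{\|c+z\|_1:\ z\in C^k(\La),\ \delta z=0\big\}.
$$
We study the numbers
\begin{equation}\label{e:minmax}
 \wt\la_i=\inf_{\dim L=i}\ \sup_{c\in L\setminus\{0\}}\frac{\|\delta c\|_\La^2}{\|c\|_*^2},
\end{equation}
where $L$ ranges over the subspaces of $C^k(\La)$ on which $\|\cdot\|_*$ is a norm. For $\La=1$ these are the min-max values of $\delta^*\delta$ on $(\ker\delta)^\perp$. For $\La>1$ they are those of the up persistent Laplacian \cite{WNW,MWW} of the Vietoris--Rips complexes at scales $\rho$ and $\La\rho$.

The Rumin complex consists of vector bundles $E^0,\dots,E^{2n+1}$ and differential operators $d_c$ between them. The bundle $E^j$ has weight $w_j=j$ if $j\le n$, and $w_j=j+1$ if $j>n$. We put
$$
 e_j=\tfrac12Qj+w_j,\qquad r=w_{k+1}-w_k .
$$
Thus $r$ is the order of $d_c$ on $E^k$. It equals $2$ if $k=n$, and $1$ otherwise. The gauge and the measure determine inner products on the bundles $E^j$, see \eqref{e:cell}. Denote by $\la_1\le\la_2\le\cdots$ the positive eigenvalues of $d_c^*d_c$ on $E^k$ with respect to these inner products.

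\begin{theorem}\label{t:main}
Let $0\le k\le2n$, and assume one of the following:
\begin{itemize}
\item[(a)] $\La=1$, the gauge is a Carnot--Carath\'eodory distance, and $k\le2$;
\item[(b)] $\La=1$ and the gauge is strictly convex;
\item[(c)] $\La>1$.
\end{itemize}
Then, for every $i\ge1$,
$$
 \lim_{\rho\to0}\rho^{-2r}\,\wt\la_i=\La^{2e_{k+1}}\la_i .
$$
Moreover, for small $\rho$, the image of the restriction map $H^k(C^\bullet(\La))\to H^k(C^\bullet(1))$ is isomorphic to $H^k(M;\R)$.
\end{theorem}

Since $\la_i\to\infty$, each $\wt\la_i$ lies below the essential spectrum for small $\rho$, and is then an eigenvalue. In cases (a) and (b) the theorem also shows that $\delta$ has closed range in degrees at most $k$. Hence the Hodge decomposition holds in degree $k$, and the dimension of the space of harmonic cochains is the Betti number.

\begin{remark}
In dimension three, case (a) covers every degree in which $d_c$ acts. Normalize $\theta$ so that $d\theta|_H$ is the area form, and let $\mu=|\theta\wedge d\theta|$. The inner products \eqref{e:cell} are invariant under the rotations of $H_x$, which act irreducibly on each $E^j_x$. So they are constant multiples of the standard ones. Therefore the $\la_i$ are the usual Rumin eigenvalues, multiplied by a constant that depends only on $k$.
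\end{remark}

\begin{remark}
We leave open the case of the Carnot--Carath\'eodory distance with $\La=1$ and $k\ge3$, which occurs in dimensions five and higher. The only missing step is Lemma \ref{l:free}, a statement about $k+1$ points of the Heisenberg group. Our proof gives no rate of convergence.
\end{remark}

We next replace $M$ by a finite set, with weights as in \cite{BIK}.

\begin{definition}\label{d:net}
An \emph{$\ep$-discretization} of $M$ is a finite set $X\subset M$ with a measure $\nu=p_*\mu$, where $p\colon M\to X$ is a Borel map such that $|x\,p(x)|\le\ep$ for all $x$. We define $\wt\la_i(X)$ by \eqref{e:norm} and \eqref{e:minmax}, with $(X,\nu)$ in place of $(M,\mu)$.
\end{definition}

\begin{theorem}\label{t:discrete}
Let $k$, $\La$ and the gauge be as in Theorem \ref{t:main}.
\begin{enumerate}
\item The conclusions of Theorem \ref{t:main} hold for $\ep$-discretizations, as $\rho\to0$ and $\ep/\rho\to0$.
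\item Let $\mu(M)=1$, and sample $N$ independent points from $\mu$. Suppose that $\rho=\rho_N\to0$ and $N\rho^Q/\log N\to\infty$. Let $\eta_i$ be the $i$-th positive eigenvalue, in degree $k$, of the unweighted up persistent Laplacian of the Vietoris--Rips complexes of the sample at scales $\rho$ and $\La\rho$. Then, almost surely,
$$
 \frac{\eta_i}{N\rho^{Q+2r}}\to\La^{2e_{k+1}}\la_i .
$$
\end{enumerate}
\end{theorem}

For $\La=1$, the operator in the second part is the ordinary combinatorial up Laplacian.

We compare the two min-max problems through a discretization map and a smoothing map, a technique of \cite{BIK,BIKL}. Here these are the de Rham and Whitney maps, as in \cite{DP}, and we work modulo closed forms, as in \cite{Dod}. We do not know our maps to be almost isometric. Instead, the sharp constants come from two-scale convergence \cite{All,CDG}, with a cell problem posed on the invariant cochains of the tangent group. The geometric input is a uniform local form of the theorems of Hausmann \cite{Hau} and Latschev \cite{Lat}, which we prove for contact manifolds.

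\medskip
Section \ref{sec:setup} introduces gauges, the Rumin complex and its inner products. In Section \ref{sec:forms} we pass between cochains and forms with bounds independent of $\rho$. Theorem \ref{t:main} and the first part of Theorem \ref{t:discrete} are proved together in Section \ref{sec:spectra}, and random samples are treated in Section \ref{sec:random}.

\section{Contact setup}\label{sec:setup}

The Reeb field of $\theta$ splits $T_xM$ as $H_x\oplus\R$. The \emph{tangent group} $G_x$ is this vector space with the product
$$
 (v,t)(v',t')=\big(v+v',\ t+t'-\tfrac12d\theta(v,v')\big).
$$
The dilations $D_s(v,t)=(sv,s^2t)$, $s>0$, are automorphisms. Both they and the left translations are affine maps. The density of $\mu$ at $x$ defines a Haar measure $\mu_x$ on $G_x$.

Let $\HH$ be the group obtained in this way from the standard symplectic form $\Omega$ on $\R^{2n}$. A \emph{Darboux chart} identifies an open subset of $M$ with an open subset of $\HH$ so that $\theta$ becomes the left-invariant form $dt+\frac12\Omega(v,dv)$. Such charts cover $M$. In a Darboux chart, left translation identifies each $G_x$ with $\HH$.

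\begin{definition}\label{d:gauge}
A \emph{gauge} is a continuous symmetric function $|xy|\ge0$ on $M\times M$, vanishing exactly on the diagonal, with the following property. There is a continuous function $\ell$ on $TM$, positive off the zero section, such that $\ell_x(D_su)=s\,\ell_x(u)$ and, in every Darboux chart,
$$
 \frac{|xy|}{\ell_x(x^{-1}y)}\to1\quad\text{as }y\to x,
$$
locally uniformly in $x$. The gauge is \emph{strictly convex} if all the sets $\{\ell_x\le1\}$ are strictly convex.
\end{definition}

The symmetry of the gauge implies $\ell_x(u^{-1})=\ell_x(u)$. We do not assume the triangle inequality.

\subsection*{Examples}
A Carnot--Carath\'eodory distance is a gauge, and $\ell_x$ is the distance from the identity for the left-invariant metric obtained by freezing the coefficients at $x$. Indeed, in a Darboux chart the two metrics are defined on the same distribution, and their ratio tends to $1$ at $x$.

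For another example, take a Riemannian distance $\dist$ on $M$, and let $\Theta(x,y)$ be the integral of $\theta$ over the shortest geodesic from $x$ to a nearby point $y$. If $x^{-1}y=(v,t)$, the integral of $\theta$ over the straight segment is $t$, so $\Theta=t+O(\dist^3)$ by the Stokes formula. Hence $(\dist^4+\Theta^2)^{1/4}$, extended away from the diagonal, is a strictly convex gauge with $\ell_x(v,t)=(|v|^4+t^2)^{1/4}$. We say that such a gauge is of \emph{Kor\'anyi type}.

\medskip
For the given gauge, call a pair $(k,\La)$ with $k\ge0$ \emph{admissible} if it satisfies (a), (b) or (c) of Theorem \ref{t:main}. Admissibility is used only through the next lemma.

\begin{lemma}\label{l:free}
Let $(k,\La)$ be admissible and $j\le k$. Suppose that $u_0,\dots,u_j\in G_x$ satisfy $\ell_x(u_a^{-1}u_b)\le1$ for all $a,b$. Then one of the points $u_a$ lies in the closure of the set
$$
 \{u\in G_x:\ \ell_x(u_b^{-1}u)<\La\ \text{ for all }b\}.
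$$
\end{lemma}

\begin{proof}
In case (c), and whenever all the points coincide, $u_0$ belongs to this set. In case (b), suppose that $u_0\ne u_1$, and let $u$ be an interior point of the segment between them. Then $u_b^{-1}u$ is an interior point of a chord of $\{\ell_x\le1\}$, so $\ell_x(u_b^{-1}u)<1$.

Consider case (a). If some $u_a$ is at distance $1$ from at most one of the other points, it suffices to move $u_a$ towards that point, if there is one, along a shortest path. So we may assume that $j=2$ and that all three distances equal $1$. Join each pair by a shortest path.

We use standard facts of contact geometry, see \cite{ABB}. The endpoint map on $L^2$ controls is a submersion at every nonzero control. Every shortest path is the projection of a unique normal extremal, whose terminal covector is the Lagrange multiplier. Take the path from $u_b$ to $u_a$, with terminal covector $\xi_{ba}$, and compose a local section of the endpoint map with the $L^2$ norm. This gives a smooth upper bound for the distance from $u_b$, which equals $1$ at $u_a$ and has differential $\xi_{ba}$ there. The restriction of $\xi_{ba}$ to the horizontal plane has norm $1$. Therefore, unless the two terminal covectors at $u_a$ are opposite, they are both negative on some vector. Moving $u_a$ in this direction decreases both distances, as required.

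If the covectors were opposite at all three vertices, the three extremals would form a closed trajectory $\xi(\tau)$ of the normal Hamiltonian flow, of unit speed. Let $Z$ be the generator of the dilations. Since $[V,Z]=V$ for every left-invariant horizontal field $V$, the function $\xi(\tau)(Z)$ has derivative $1$ along such a trajectory. So the trajectory cannot be closed.
\end{proof}

\subsection*{The Rumin complex}
We recall the construction of \cite{R1} in the form given in \cite{R3}. A $j$-form is uniquely $\alpha+\theta\wedge\beta$, where $\alpha$ and $\beta$ are annihilated by the Reeb field. The two summands have \emph{weights} $j$ and $j+1$. Then $d=d_0+d_1+d_2$, where $d_a$ raises the weight by $a$, and
$$
 d_0(\alpha+\theta\wedge\beta)=d\theta\wedge\beta .
$$
At a point $x$, the map $d_0$ is the exterior derivative of left-invariant forms on $G_x$.

Fix an auxiliary metric $g_H$ on $H$ compatible with $d\theta$, and put
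$$
 g_\rho=\rho^{-2}g_H+\rho^{-4}\theta^2 .
$$
Let $q$ be the inverse of $d_0\colon(\ker d_0)^\perp\to\im d_0$, extended by zero on $(\im d_0)^\perp$. It preserves the weight and does not depend on $\rho$. The map $P=1-qd_0-d_0q$ is the orthogonal projection onto a subbundle $E^j\cong\ker d_0/\im d_0$. By the Lefschetz decomposition, $E^j$ has pure weight $w_j$.

The map $q$ kills multiples of $\theta$ and takes values in them. Hence $q^2=0$ and $qdq=q$. It follows that $\Pi=1-qd-dq$ is a projection which commutes with $d$, and that $q\Pi=\Pi q=0$. Define
$$
 \pi=P\Pi,\qquad \iota=\Pi|_E,\qquad d_c=\pi d\iota .
$$
Then
\begin{equation}\label{e:rumin}
 \pi\iota=1,\qquad \iota\pi=1-qd-dq,\qquad \pi d=d_c\pi,\qquad d\iota=\iota d_c .
\end{equation}
Explicitly, $\pi=P-Pdq$ and $\iota\om=\om-q(d_1+d_2)\om$. In particular, $\iota\om-\om$ has higher weight than $\om$.

We need one analytic result. By Rumin's hypoellipticity theorem \cite{R1}, see also \cite{RS}, the following holds for the metric $g_1$. The space $L^2(E^j)$ has an orthonormal basis of smooth eigenforms of $d_c^*d_c$, and only finitely many of them have eigenvalues in any interval $(0,C]$. Every cohomology class contains a smooth harmonic form, which is orthogonal to the exact forms. Let $d_c$ act on $L^2$ sections in the sense of distributions. Expansion in this basis gives two consequences, which remain true for any equivalent $L^2$ norms.
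\begin{itemize}
\item[(R1)] Smooth sections are dense in $\{\om\in L^2:d_c\om\in L^2\}$ for the graph norm, and smooth closed sections are dense in the closed $L^2$ sections.
\item[(R2)] If $\om_m\wto\om$ in $L^2$ and $d_c\om_m$ is bounded in $L^2$, then the distance from $\om_m-\om$ to the space of closed sections tends to zero.
\end{itemize}

\subsection*{The limit inner products}
A left-invariant $j$-cochain on $G_x$ is determined by its values on tuples $(u_0,\dots,u_j)$ with $u_0=0$. We regard it as a function of $(u_1,\dots,u_j)$ on
$$
 U_x^j(s)=\{(u_1,\dots,u_j):\ \ell_x(u_a^{-1}u_b)<s\ \text{ for }0\le a,b\le j\},
$$
and give this set the measure $\mu_x^j/(j+1)!$. The coboundary becomes the bounded operator
$$
 \delta_0f(u_1,\dots,u_{j+1})=f(u_1^{-1}u_2,\dots,u_1^{-1}u_{j+1})
 +\sum_{a=1}^{j+1}(-1)^af(u_1,\dots,u_{a-1},u_{a+1},\dots,u_{j+1}).
$$
A $j$-covector $\xi$ at $x$ extends to a left-invariant form on $G_x$. Let $R_0\xi$ be its integral over the affine simplex with vertices $u_0,\dots,u_j$. This is an invariant cochain, and $\delta_0R_0=R_0d_0$. For $\xi\in E^j_x$, define
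\begin{equation}\label{e:cell}
 |\xi|_x=\inf\big\{\|R_0\xi+\delta_0\chi\|_{L^2(U^j_x(1))}:\ \chi\in L^2(U^{j-1}_x(1))\big\}.
\end{equation}
For $j=0$ this is the absolute value. For $j=1$ we get $|\xi|_x^2=\frac12\int_{\{\ell_x<1\}}\xi(u)^2\,d\mu_x(u)$.

\begin{lemma}\label{l:cell}
Formula \eqref{e:cell} defines a Euclidean norm on $E^j_x$, which depends continuously on $x$. The same infimum over $U_x^j(s)$ equals $s^{e_j}|\xi|_x$.
\end{lemma}

\begin{proof}
The last claim follows by applying $D_s$, which multiplies $\xi$ by $s^{w_j}$ and $\mu_x^j$ by $s^{Qj}$. The infimum increases with the domain. In a Darboux chart, $U^j_{x'}(1)$ lies between $U^j_x(s)$ and $U^j_x(1/s)$, with $s\to1$ as $x'\to x$. This proves continuity.

Being a quotient of a Hilbert norm, $|\cdot|_x$ is a Euclidean seminorm. To show that it is a norm we use the van Est map \cite{vE}. For a cochain $f$ that is smooth near the diagonal, let $Vf$ be the form obtained by differentiating $f$ once in each of the last $j$ variables and restricting to the diagonal. Thus $V(f_0\otimes\dots\otimes f_j)=f_0\,df_1\wedge\dots\wedge df_j$. One has $V\delta=dV$ and $VR_0\xi=\xi$. Given a smooth probability density $\varphi$ on $G_x$ supported near $0$, put
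$$
 f_\varphi(u_0,\dots,u_j)=\int f(u_0u_0',\dots,u_ju_j')\prod_a\varphi(u_a')\,d\mu_x(u_a').
$$
Then $f\mapsto Vf_\varphi$ is a continuous chain map from invariant $L^2$ cochains to invariant forms. If $|\xi|_x=0$, then $R_0\xi$ is a limit of coboundaries, so $V(R_0\xi)_\varphi\in\im d_0$. Letting $\varphi$ concentrate at $0$ gives $\xi\in\im d_0$. As $\xi\in E^j_x$, this means $\xi=0$.
\end{proof}

For a section $\om$ of $E^j$ we write $\|\om\|^2=\int_M|\om(x)|_x^2\,d\mu(x)$, and denote by $\|\om\|_*$ the distance from $\om$ to the closed $L^2$ sections. By (R2), the positive spectrum of $d_c^*d_c$ for these norms is discrete, and
\begin{equation}\label{e:minmax-rumin}
 \la_i=\inf_{\dim L=i}\ \sup_{\om\in L\setminus\{0\}}\frac{\|d_c\om\|^2}{\|\om\|_*^2}.
\end{equation}
Here $L$ ranges over the subspaces of $\{\om\in L^2(E^k):d_c\om\in L^2\}$ on which $\|\cdot\|_*$ is a norm. By (R1), it suffices to take spaces of smooth sections.

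\section{Cochains and differential forms}\label{sec:forms}

In this section and the next, $(X,\nu)$ is either an $\ep$-discretization or $(M,\mu)$ itself. In the latter case $p$ is the identity and $\ep=0$. The sets $U^j(s)$ and the spaces $C^j(s)$ refer to $X$. Limits are taken along a sequence on which $\rho\to0$ and $\ep/\rho\to0$, and ``for small $\rho$'' means far enough along this sequence. Constants do not depend on the term of the sequence. We use without further comment that the antisymmetrization $\Alt$ commutes with $\delta$ and does not increase the norms \eqref{e:norm}.

\subsection{Preparations and notations}
Fix finitely many disjoint open sets, each with compact closure in a chosen Darboux chart, whose union $M^\circ$ has full measure. For $x$ in the closure of one of them, define the \emph{rescaled chart}
$$
 \Phi_x(u)=x\,D_\rho u,\qquad u\in\HH .
$$
The following hold on each compact subset of $\HH$, uniformly in $x$. The metric $\Phi_x^*g_\rho$ converges smoothly to a left-invariant metric, since its coefficients in a left-invariant frame are those of $g_1$ at $xD_\rho u$. The map $\Phi_x^{-1}p\,\Phi_x$ converges uniformly to the identity. By Definition \ref{d:gauge},
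\begin{equation}\label{e:blowup}
 \rho^{-1}|\Phi_x(u)\,\Phi_x(u')|\to\ell_x(u^{-1}u')\quad\text{uniformly}.
\end{equation}
In particular, the metrics $g_\rho$ have uniformly bounded geometry, and a $g_\rho$-ball of fixed radius has $\mu$-measure comparable to $\rho^Q$. Two points are at bounded $g_\rho$-distance if and only if their gauge distance is $O(\rho)$.

Let $\Delta_\rho$ be the Hodge Laplacian of $g_\rho$. For an integer $m$, put
$$
 \|\beta\|_{(m)}=\rho^{Q/2}\,\|(1+\Delta_\rho)^{m/2}\beta\|_{L^2(g_\rho)} .
$$
By bounded geometry (see \cite{Sh}), for $m\ge0$ this norm is uniformly equivalent to the one defined by covariant derivatives. The map $q$ converges smoothly in the rescaled charts. So it is uniformly bounded in each of these norms, by duality for negative $m$. Let $\beta^\#(x)$ be the $C^1$ norm of $\beta$, for $g_\rho$, on the $g_\rho$-ball of a fixed radius about $x$. The local Sobolev inequality gives
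\begin{equation}\label{e:sobolev}
 \|\beta^\#\|_{L^2(\mu)}\le C\|\beta\|_{(n+2)} .
\end{equation}

We write $\beta^\rho$ for the form obtained from $\beta$ by multiplying its part of weight $w$ by $\rho^w$. The $L^2(g_1)$ norm of $\beta^\rho$ equals $\|\beta\|_{(0)}$. In a left-invariant frame, the value of $\Phi_x^*\beta$ at $u$ is $\beta^\rho(xD_\rho u)$. Moreover,
\begin{equation}\label{e:d-scaled}
 (d\beta)^\rho=(d_0+\rho d_1+\rho^2d_2)\beta^\rho .
\end{equation}

\smallskip
\emph{The de Rham map.} Choose a connection on $TM$ for which $H$ and the Reeb field are parallel. For a tuple $\sigma=(x_0,\dots,x_j)$ of nearby points, let $[\sigma]$ be the singular simplex that sends barycentric coordinates $(t_a)$ to the nearby solution $z$ of $\sum t_a\exp_z^{-1}(x_a)=0$. This construction respects faces and permutations. In the rescaled charts the connection converges smoothly to the one for which left-invariant fields are parallel. The geodesics of the latter are straight lines. By the implicit function theorem, $\Phi_x^{-1}\circ[\sigma]$ is therefore within $o(1)$, in $C^1$, of the affine simplex with the same vertices, provided that these stay in a compact set. Define
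$$
 R\beta(\sigma)=\int_{[\sigma]}\beta .
$$
This is an alternating cochain. By the Stokes formula and \eqref{e:sobolev}, for every fixed $s$,
\begin{equation}\label{e:R}
 \delta R=Rd,\qquad \|R\beta\|_s\le C\|\beta\|_{(n+2)} .
\end{equation}

\smallskip
\emph{The Whitney map.} Let $\ga>0$ be a small number, independent of $\rho$. Let $Y\subset M$ be a maximal $\ga$-separated set for $g_\rho$. Choose a partition of unity $\{\varphi_y\}_{y\in Y}$ subordinate to the $g_\rho$-balls of radius $2\ga$, with derivatives of each order bounded independently of $\rho$. Let $\nu_y$ be the image under $p$ of the normalized restriction of $\mu$ to the $g_\rho$-ball of radius $\ga$ about $y$. Then $\nu_y\le C\rho^{-Q}\nu$. Here and below the constants $C$ may depend on $\ga$. Set
$$
 \bar c(y_0,\dots,y_j)=\int c\,d\nu_{y_0}\cdots d\nu_{y_j},\qquad
 Ic=\sum_{y_0,\dots,y_j}\bar c(y_0,\dots,y_j)\,\varphi_{y_0}\,d\varphi_{y_1}\wedge\dots\wedge d\varphi_{y_j}.
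$$
If $\ga$ is small in terms of $s$, then $Ic$ is defined for $c\in C^j(s)$. Averaging against probability measures commutes with $\delta$, and $\sum\varphi_y=1$, $\sum d\varphi_y=0$. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{e:I}
 dI=I\delta,\qquad \|Ic\|_{(m)}\le C_m\|c\|_s\quad\text{for all }m .
\end{equation}
Finally, put $Jc=(\pi Ic)^\rho=\rho^{w_j}\pi Ic$. By \eqref{e:rumin} and \eqref{e:I},
\begin{equation}\label{e:J}
 \|Jc\|\le C\|c\|_s,\qquad d_cJc=\rho^{w_j-w_{j+1}}J\delta c .
\end{equation}

\subsection{A bounded homotopy}
Fix $0<s'\le s$ and $k\ge0$ such that $(k,s/s')$ is admissible. For $\sigma=(x_0,\dots,x_j)\in U^j(s')$, $\kappa\in(0,s)$ and $A>0$, define a finite flag complex $K(\sigma,\kappa,A)$ as follows. Its vertices are the entries of $\sigma$ and the points of $Y$ within $g_\rho$-distance $A$ of $x_0$. All these vertices are formally distinct. Any two entries of $\sigma$ are adjacent. Any other pair of vertices is adjacent if its gauge distance is less than $(s-\kappa)\rho$.

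\begin{lemma}\label{l:fill}
Given $\kappa$ and $A$, there are $\kappa'\in(0,\kappa)$ and $A'>A$ with the following property. If $\ga$ is small enough, then for small $\rho$ the inclusion
$$
 K(\sigma,\kappa,A)\subset K(\sigma,\kappa',A')
$$
is zero on reduced real homology, for all $\sigma\in U^j(s')$ with $j\le k$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that there is $\kappa_1\in(0,\kappa)$ such that, for every nonempty subtuple $\tau$ of $\sigma$, some $y_\tau\in Y$ satisfies
\begin{equation}\label{e:apex}
 |y_\tau z|<(s-\kappa_1)\rho
\end{equation}
whenever $z$ is an entry of $\tau$, or is within gauge distance $(s-\kappa)\rho$ of all entries of $\tau$.

Consider a configuration consisting of a center $x$ of a rescaled chart and at most $k+1$ points $u_0=0,u_1,\dots$ with $\ell_x(u_a^{-1}u_b)\le s'$. Lemma \ref{l:free}, after a dilation, gives an index $a$ and a point $u$, as close to $u_a$ as we wish, with $\ell_x(u^{-1}u_b)<s$ for all $b$. If $u$ is close enough to $u_a$, then $\ell_x(u^{-1}u')<s$ also for all $u'$ in the compact set $\{\ell_x(u_a^{-1}u')\le s-\kappa/2\}$. These inequalities hold with a positive margin for all nearby configurations. The configurations form a compact set, so one margin works on a neighborhood of this set. For small $\rho$, the tuple $\tau$, read in a rescaled chart at its first entry, lies in this neighborhood. Let $y_\tau$ be a point of $Y$ that is $g_\rho$-nearest to $\Phi_x(u)$. The claim follows from \eqref{e:blowup} when $\ga$ is small.

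\emph{Step 2.} We use augmented oriented chains, and write $*$ for the join. A cycle of $K(\sigma,\kappa,A)$ has the form $\sum_\tau\tau*z_\tau$. Here $\tau$ runs over the subtuples of $\sigma$, including the empty one, and $z_\tau$ has its vertices in $Y$. Let $b$ be the largest size of a subtuple with $z_\tau\ne0$, and suppose that $b\ge1$. For $\tau$ of size $b$ we have $\partial z_\tau=0$, and therefore
$$
 \partial(\tau*y_\tau*z_\tau)=\partial\tau*y_\tau*z_\tau\pm\tau*z_\tau .
$$
By \eqref{e:apex}, the chain $\tau*y_\tau*z_\tau$ lies in $K(\sigma,\kappa_1,A_1)$, where $A_1$ does not depend on $\rho$ or $\ga$. In this complex our cycle is homologous to a cycle with a smaller $b$. We repeat Steps 1 and 2 at most $k+1$ times. The result is a cycle with all vertices in $Y$, in a complex $K(\sigma,\kappa_2,A_2)$.

\emph{Step 3.} Work in a rescaled chart $\Phi$ at $x_0$. For a vertex $y\in Y$ of this complex and $t\in[0,1]$, let $f_t(y)$ be a point of $Y$ that is $g_\rho$-nearest to $\Phi D_t\Phi^{-1}(y)$. Then $f_1$ is the identity, and $f_0$ can be taken constant. We have
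$$
 \ell_{x_0}\big((D_tu)^{-1}D_tu'\big)=t\,\ell_{x_0}(u^{-1}u').
$$
Let $y,y'$ be equal or adjacent. By \eqref{e:blowup} and uniform continuity, $|f_t(y)f_{t'}(y')|<(s-\kappa_2/2)\rho$ as soon as $|t-t'|$, $\ga$ and $\rho$ are small. So a finite sequence of contiguous simplicial maps into some $K(\sigma,\kappa_2/2,A')$ joins $f_1$ to $f_0$. Hence the cycle bounds there.
\end{proof}

\begin{proposition}\label{p:homotopy}
Let $(k,s/s')$ be admissible and let $\ga$ be small enough. For small $\rho$ there are uniformly bounded operators $h\colon C^{j+1}(s)\to C^j(s')$, $j\le k$, such that
\begin{equation}\label{e:homotopy}
 c-RIc=\delta hc+h\delta c\quad\text{on }U^j(s')
\end{equation}
for all $c\in C^j(s)$ with $j\le k$. For $j=0$ the term $\delta hc$ is absent.
\end{proposition}

\begin{proof}
For $\sigma\in U^j(s')$, let $\sigma_a$ be its faces, and put
$$
 W\sigma=\sum_{y_0,\dots,y_j}\Big(\int_{[\sigma]}\varphi_{y_0}\,d\varphi_{y_1}\wedge\dots\wedge d\varphi_{y_j}\Big)\,y_0*\dots*y_j .
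$$
Then $RIc(\sigma)=\bar c(W\sigma)$. The Stokes formula gives $\partial W\sigma=\sum(-1)^aW\sigma_a$, and for $j=0$ the coefficients of $W\sigma$ add up to $1$. For small $\ga$, the chain $W\sigma$ lies in $K(\sigma,s/2,A)$ with $A$ independent of $\ga$, and its coefficients are bounded.

By induction on $j\le k$, we construct chains $F\sigma$ in complexes $K(\sigma,\kappa_j,A_j)$ such that
\begin{equation}\label{e:F}
 \partial F\sigma=\sigma-W\sigma-\sum_a(-1)^aF\sigma_a ,
\end{equation}
where the sum is absent for $j=0$. By the previous step, the right-hand side is a reduced cycle in a complex $K(\sigma,\kappa,A)$ with fixed $\kappa$ and $A$. Lemma \ref{l:fill} provides $\kappa_j$ and $A_j$. Let $F\sigma$ be the filling of least Euclidean norm in $K(\sigma,\kappa_j,A_j)$. It is a Borel function of $\sigma$.

The numbers $\kappa_j$ and $A_j$ do not depend on $\ga$, so every sufficiently small $\ga$ serves for all the steps. Once $\ga$ is fixed, our complexes have a bounded number of vertices, and thus finitely many combinatorial types. Hence the coefficients of $F\sigma$ are bounded.

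Extend the definition of $\bar c$ to the simplices of these complexes: keep the entries of $\sigma$ fixed, and average each vertex $y\in Y$ against $\nu_y$. For small $\ga$, the margin $\kappa_j\rho$ ensures that only tuples in $U^\bullet(s)$ are used. For $c\in C^{j+1}(s)$, put $h'c(\sigma)=\bar c(F\sigma)$. Extending $c$ by zero, we get
$$
 |h'c(\sigma)|^2\le C\sum_{\tau\subset\sigma}\rho^{-Qb}\int c(\tau,z_1,\dots,z_b)^2\,d\nu^b(z),
 \qquad b=j+2-|\tau|,
$$
where the points $z_a$ range over a bounded $g_\rho$-neighborhood of $\sigma$. Integrate over $\sigma$. The $b-1$ entries outside $\tau$ contribute a factor of at most $C\rho^{Q(b-1)}$. By \eqref{e:norm}, we obtain $\|h'c\|_{s'}\le C\|c\|_s$.

Evaluating $\bar c$ on \eqref{e:F} gives \eqref{e:homotopy} with $h'$ in place of $h$, first for bounded Borel $c$ and then, by continuity, for all $c$. It remains to set $h=\Alt h'$.
\end{proof}

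From now on $k$ and $\La$ are as in Theorem \ref{t:main}. The next estimate rules out spurious small eigenvalues.

\begin{lemma}\label{l:poincare}
If $\ga$ is small enough, then for small $\rho$ and all $c\in C^k(\La)$,
$$
 \|c\|_*\le C\|Jc\|_*+C\|\delta c\|_\La .
$$
\end{lemma}

\begin{proof}
Let $\beta=Ic$, and let $\alpha$ be the coexact part of $\beta$ for the metric $g_\rho$. Apply \eqref{e:homotopy} with $s'=1$ and $s=\La$, and extend $hc$ by zero. Both $\delta hc$ and $R(\beta-\alpha)$ are then cocycles in $C^k(\La)$. By \eqref{e:R},
$$
 \|c\|_*\le\|R\alpha\|_1+\|h\delta c\|_1\le C\|\alpha\|_{(n+2)}+C\|\delta c\|_\La .
$$
Since $\alpha$ is coexact and $d\alpha=I\delta c$, the spectral theorem and \eqref{e:I} give
$$
 \|\alpha\|_{(n+2)}\le C\|\alpha\|_{(-1)}+C\|d\alpha\|_{(n+1)}\le C\|\alpha\|_{(-1)}+C\|\delta c\|_\La .
$$
Let $\zeta$ be a smooth closed section of $E^k$. By \eqref{e:rumin}, the form $\iota(\pi\beta-\zeta)+qd\beta$ differs from $\beta$ by a closed form, so its coexact part is $\alpha$. The projection onto coexact forms commutes with $\Delta_\rho$, and $\iota=1-qd$ is uniformly bounded from $\|\cdot\|_{(0)}$ to $\|\cdot\|_{(-1)}$. Therefore
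$$
 \|\alpha\|_{(-1)}\le C\|\pi\beta-\zeta\|_{(0)}+C\|d\beta\|_{(0)}
 \le C\|Jc-\rho^{w_k}\zeta\|+C\|\delta c\|_\La .
$$
Take the infimum over $\zeta$ and use (R1).
\end{proof}

\section{Convergence of the spectra}\label{sec:spectra}

\subsection{Limits of cochains}
Let $\U^j(s)$ be the open set of pairs $(x,u)$ with $x\in M^\circ$ and $u\in U^j_x(s)$. It carries the measure $d\mu(x)\,d\mu_x^j(u)/(j+1)!$, and $R_0$ and $\delta_0$ act fiberwise. The \emph{unfolding} of $c\in C^j(s)$ is
$$
 \wh c(x,u_1,\dots,u_j)=c\big(p(x),\,p(xD_\rho u_1),\dots,p(xD_\rho u_j)\big).
$$
On any compact subset of $\U^j(s)$ it is defined for small $\rho$. By a change of variables, its $L^2$ norm there is at most $(1+o(1))\|c\|_s$. So a bounded sequence $c_\rho\in C^j(s)$ has a subsequence whose unfoldings converge weakly on compact sets. We write $\wh c_\rho\wto f$, and note that
\begin{equation}\label{e:lsc}
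 \|f\|_{L^2(\U^j(s))}\le\liminf\|c_\rho\|_s .
\end{equation}

\begin{lemma}\label{l:unfold}
{\rm(i)} If $c_\rho$ is bounded in $C^j(s)$ and $\wh c_\rho\wto f$, then $\wh{\delta c_\rho}\wto\delta_0f$.

{\rm(ii)} If $\|\beta_\rho\|_{(n+2)}$ is bounded and $(\beta_\rho)^\rho\wto b$ in $L^2$, then $\wh{R\beta_\rho}\wto R_0b$.
\end{lemma}

\begin{proof}
(i) The function $\wh{\delta c_\rho}$ is given by the formula for $\delta_0\wh c_\rho$, except that the first term has base point $xD_\rho u_1$ instead of $x$. Integrate this term against a continuous test function with compact support, and take $xD_\rho u_1$ as a new variable. Right translations preserve the Lebesgue measure of the chart. The test function and the density of $\mu$ change by $o(1)$ uniformly. So the shift does not affect the limit.

(ii) Up to an error $o(1)\beta_\rho^\#(x)$, the value $\wh{R\beta_\rho}(x,u)$ is the integral of $\Phi_x^*\beta_\rho$ over the affine simplex with vertices $0,u_1,\dots,u_j$. The error tends to zero in $L^2$ by \eqref{e:sobolev}. At the point $u'=\sum t_au_a$ of the simplex, the form $\Phi_x^*\beta_\rho$ equals $(\beta_\rho)^\rho(xD_\rho u')$ in the left-invariant frame. As in (i), the shift by $D_\rho u'$ does not affect the weak limit. So the limit is the integral of the invariant form $b(x)$.
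\end{proof}

\begin{definition}
Let $c_\rho$ be bounded in $C^j(s)$, with $\wh c_\rho\wto f$. A section $\om\in L^2(E^j)$ is the \emph{limit class} of $c_\rho$ if, for some $s'\in(0,s]$ and $\chi\in L^2(\U^{j-1}(s'))$,
$$
 f=R_0\om+\delta_0\chi\quad\text{on }\U^j(s').
$$
\end{definition}

By Lemma \ref{l:cell}, the limit class is unique. It depends linearly on the sequence.

\begin{lemma}\label{l:class}
Let $c_\rho$ be bounded in $C^j(s)$, with $\|\delta c_\rho\|_s\to0$ and $\wh c_\rho\wto f$. Then $c_\rho$ has a limit class $\om$, and
$$
 s^{e_j}\|\om\|\le\liminf\|c_\rho\|_s .
$$
Moreover, $Jc_\rho\wto\om$ whenever $\ga$ is small enough in terms of $j$ and $s$.
\end{lemma}

\begin{proof}
Take $s'<s$. The pair $(j,s/s')$ is admissible by (c), so Proposition \ref{p:homotopy} applies for small $\ga$. Put $\beta_\rho=Ic_\rho$. Along a subsequence, $(\beta_\rho)^\rho\wto b$ and $\wh{hc_\rho}\wto\chi$. Since $\|d\beta_\rho\|_{(0)}\to0$, formula \eqref{e:d-scaled} gives $d_0b=0$. Hence $b=\om+d_0qb$, where $\om=Pb$. By \eqref{e:homotopy} and Lemma \ref{l:unfold},
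$$
 f=R_0b+\delta_0\chi=R_0\om+\delta_0(\chi+R_0qb)\quad\text{on }\U^j(s').
$$
So $\om$ is the limit class. In particular, it does not depend on $s'$, on $\ga$, or on the subsequence. Lemma \ref{l:cell} and \eqref{e:lsc} give $(s')^{e_j}\|\om\|\le\liminf\|c_\rho\|_s$, and we let $s'\to s$.

For the last claim take $s'=s/2$. The sequence $Jc_\rho$ is bounded. Using \eqref{e:d-scaled} again, we get
$$
 Jc_\rho=P(\beta_\rho)^\rho-P(dq\beta_\rho)^\rho\wto Pb-Pd_0qb=\om .
$$
Every subsequence has a further subsequence on which this holds, so the whole sequence converges.
\end{proof}

In the other direction, for a smooth section $\om$ of $E^j$ we put $S\om=\rho^{-w_j}R\iota\om$. By \eqref{e:rumin} and \eqref{e:R},
\begin{equation}\label{e:S}
 \delta S\om=\rho^{w_{j+1}-w_j}Sd_c\om .
\end{equation}
For a continuous function $\chi$ with compact support in $\U^{j-1}(s)$, define the \emph{corrector}
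$$
 \chi_\rho=\Alt\chi'_\rho,\qquad
 \chi'_\rho(x_0,\dots,x_{j-1})=\chi\big(x_0,D_{1/\rho}(x_0^{-1}x_1),\dots,D_{1/\rho}(x_0^{-1}x_{j-1})\big),
$$
where $\chi$ is extended by zero. It is linear in $\chi$, and bounded in $C^{j-1}(s'')$ for every fixed $s''$.

\begin{lemma}\label{l:recovery}
The sequence $S\om$ is bounded in $C^j(s)$ and has limit class $\om$. For $\chi$ as above,
$$
 \limsup\|S\om+\delta\chi_\rho\|_s\le\|R_0\om+\delta_0\chi\|_{L^2(\U^j(s))} .
$$
The infimum of the right-hand side over $\chi$ is $s^{e_j}\|\om\|$.
\end{lemma}

\begin{proof}
Since $\iota\om-\om$ has higher weight than $\om$, we have $(\rho^{-w_j}\iota\om)^\rho=\om+O(\rho)$. Hence $\wh{S\om}\to R_0\om$ uniformly for bounded $u$, which proves the first claim. The uniform continuity of $\chi$ gives $\wh{\delta\chi'_\rho}\to\delta_0\chi$ in the same sense. By homogeneity, the set $\{\max_{a,b}\ell_x(u_a^{-1}u_b)=s\}$ has measure zero. So \eqref{e:blowup} and dominated convergence show that
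$$
 \|S\om+\delta\chi'_\rho\|_s\to\|R_0\om+\delta_0\chi\|_{L^2(\U^j(s))} .
$$
Applying $\Alt$ gives the inequality.

Since $\delta_0$ is bounded, the infimum does not change if $\chi$ ranges over all of $L^2(\U^{j-1}(s))$. It can then be taken fiberwise, by choosing $\chi(x,\cdot)$ measurably from a countable dense family. The last claim now follows from Lemma \ref{l:cell}.
\end{proof}

\begin{proposition}\label{p:limit}
Let $c_\rho\in C^k(\La)$ be such that $\|c_\rho\|_1$ and $\rho^{-r}\|\delta c_\rho\|_\La$ are bounded. Then a subsequence of $c_\rho$, viewed in $C^k(1)$, has a limit class. Along any subsequence with limit class $\om$, we have $d_c\om\in L^2$ and
\begin{equation}\label{e:two}
 \La^{e_{k+1}}\|d_c\om\|\le\liminf\rho^{-r}\|\delta c_\rho\|_\La,\qquad
 \|\om\|_*=\lim\|c_\rho\|_* .
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{l:class}. To prove \eqref{e:two}, we may pass to further subsequences. Fix $\ga$ small enough for Lemma \ref{l:poincare}, and for Lemma \ref{l:class} with $(j,s)=(k,1)$ and $(j,s)=(k+1,\La)$. We may assume that the cocycles $\rho^{-r}\delta c_\rho$ have a limit class $\psi$. By \eqref{e:J},
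$$
 d_cJc_\rho=J(\rho^{-r}\delta c_\rho).
$$
Passing to weak limits gives $d_c\om=\psi$. The inequality in \eqref{e:two} now follows from Lemma \ref{l:class}.

Choose cocycles $z_\rho\in C^k(\La)$ with $\|c_\rho+z_\rho\|_1\le\|c_\rho\|_*+\rho$. They are bounded in $C^k(1)$, so we may assume that they have a limit class $\zeta$. By the inequality just proved, $d_c\zeta=0$. Hence
$$
 \|\om\|_*\le\|\om+\zeta\|\le\liminf\|c_\rho+z_\rho\|_1=\liminf\|c_\rho\|_* .
$$

For the reverse inequality, let $\eta>0$. Approximate the element of least norm in $\om+\ker d_c$ by a smooth section $\om'$, so that $\|\om'\|\le\|\om\|_*+\eta$ and $\|\om-\om'\|_*\le\eta$. Coboundaries of correctors are cocycles in $C^k(\La)$. So Lemma \ref{l:recovery} with $s=1$ gives
$$
 \limsup\|S\om'\|_*\le\|\om'\|\le\|\om\|_*+\eta .
$$
Put $c'_\rho=c_\rho-S\om'$. By \eqref{e:S}, $\|\delta c'_\rho\|_\La=O(\rho^r)$. Hence $Jc'_\rho\wto\om-\om'$ by Lemma \ref{l:class}, and $d_cJc'_\rho$ is bounded by \eqref{e:J}. It follows from (R2) that $\|Jc'_\rho\|_*\to\|\om-\om'\|_*\le\eta$. Lemma \ref{l:poincare} then gives $\limsup\|c'_\rho\|_*\le C\eta$, with $C$ independent of $\eta$. Thus
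$$
 \limsup\|c_\rho\|_*\le\|\om\|_*+(C+1)\eta,
$$
and we let $\eta\to0$.
\end{proof}

\subsection{Upper bound for $\wt\la_i$}

\begin{proposition}\label{p:upper}
For every $i$, we have $\limsup\rho^{-2r}\wt\la_i\le\La^{2e_{k+1}}\la_i$.
\end{proposition}

\begin{proof}
Let $\eta>0$. By \eqref{e:minmax-rumin}, there is an $i$-dimensional space $L$ of smooth sections of $E^k$ on which $\|\cdot\|_*$ is a norm and $\|d_c\om\|\le(\la_i^{1/2}+\eta)\|\om\|_*$.

In $L^2(\U^{k+1}(\La))$, project $R_0d_c\om$ onto the orthogonal complement of $\im\delta_0$. The projection is linear in $\om$, and its norm is $\La^{e_{k+1}}\|d_c\om\|$ by Lemma \ref{l:recovery}. Approximating it on a basis of $L$, we find continuous compactly supported functions $\chi(\om)$, linear in $\om\in L$, such that
$$
 \|R_0d_c\om+\delta_0\chi(\om)\|_{L^2(\U^{k+1}(\La))}\le\La^{e_{k+1}}(\la_i^{1/2}+2\eta)\|\om\|_* .
$$
Define $c_\rho(\om)=S\om+\rho^r\chi(\om)_\rho$. This sequence has limit class $\om$, and by \eqref{e:S},
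$$
 \rho^{-r}\delta c_\rho(\om)=Sd_c\om+\delta\chi(\om)_\rho .
$$
Lemma \ref{l:recovery} and Proposition \ref{p:limit} give
$$
 \limsup\rho^{-r}\|\delta c_\rho(\om)\|_\La\le\La^{e_{k+1}}(\la_i^{1/2}+2\eta)\|\om\|_*,
 \qquad \lim\|c_\rho(\om)\|_*=\|\om\|_* .
$$
The quantities under the limits are uniformly bounded seminorms on the finite-dimensional space $L$. So both relations are uniform on its unit sphere. For small $\rho$ we may therefore use $c_\rho(L)$ in \eqref{e:minmax}. Letting $\eta\to0$ completes the proof.
\end{proof}

\subsection{Lower bound for $\wt\la_i$}

\begin{proposition}\label{p:lower}
For every $i$, we have $\liminf\rho^{-2r}\wt\la_i\ge\La^{2e_{k+1}}\la_i$.
\end{proposition}

\begin{proof}
Suppose that $\rho^{-2r}\wt\la_i<B^2$ along a subsequence, where $B>0$. By \eqref{e:minmax}, there are linear maps $c_\rho\colon\R^i\to C^k(\La)$ with
$$
 \|c_\rho(t)\|_*=|t|,\qquad \rho^{-r}\|\delta c_\rho(t)\|_\La\le B|t| .
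$$
Adding cocycles changes neither quantity. So we may assume that the images of the basis vectors are bounded in $C^k(1)$. After passing to a subsequence, they have limit classes. Then $c_\rho(t)$ has a limit class $\om(t)$, linear in $t$. Proposition \ref{p:limit} gives
$$
 \|\om(t)\|_*=|t|,\qquad \La^{e_{k+1}}\|d_c\om(t)\|\le B|t| .
$$
Using the space $\om(\R^i)$ in \eqref{e:minmax-rumin}, we get $\La^{2e_{k+1}}\la_i\le B^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and of Theorem \ref{t:discrete}(1)]
The convergence of the eigenvalues is the content of Propositions \ref{p:upper} and \ref{p:lower}.

The map $R$ sends $H^k(M;\R)$ into the image of $H^k(C^\bullet(\La))\to H^k(C^\bullet(1))$. It is onto this image, because \eqref{e:homotopy} gives $c=RIc+\delta hc$ on $U^k(1)$ for every cocycle $c\in C^k(\La)$. Suppose that it fails to be injective along a sequence. By \eqref{e:rumin}, $\iota$ induces an isomorphism in cohomology. So there are $g_1$-harmonic sections $\om_\rho$ of $E^k$, of norm one, such that $S\om_\rho$ is a coboundary in $C^k(1)$. They lie in a finite-dimensional space, and we may assume that $\om_\rho\to\om\ne0$. Then $S\om_\rho$ has limit class $\om$, and $JS\om_\rho\wto\om$ by Lemma \ref{l:class}. But $JS\om_\rho$ is exact by \eqref{e:J}, hence $g_1$-orthogonal to $\om$. This is a contradiction.
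\end{proof}

\section{Discretization by random samples}\label{sec:random}

It remains to show that a random sample is an $\ep$-discretization with almost equal weights.

\begin{proof}[Proof of Theorem \ref{t:discrete}(2)]
Choose $\ep=\ep_N$ so that $\ep/\rho\to0$ and $N\ep^Q/\log N\to\infty$. Partition $M$ into the Voronoi cells of a maximal $1$-separated set for the metric $g_\ep$. Each cell $V$ has gauge diameter at most $C\ep$ and measure at least $\ep^Q/C$. In particular, there are at most $N$ cells when $N$ is large. Let $N_V$ be the number of sample points in $V$. For $t\in(0,1)$, the Chernoff bound gives
$$
 \mathbb P\big(|N_V-N\mu(V)|>tN\mu(V)\big)\le2\exp(-t^2N\ep^Q/3C).
$$
By the union bound and the Borel--Cantelli lemma, almost surely $N_V=(1+o(1))N\mu(V)$, uniformly in $V$.

Divide each cell $V$ into $N_V$ Borel sets of equal measure, and let $p$ send them to the $N_V$ sample points in $V$. This makes the sample $X$ a $C\ep$-discretization in which every weight is $(1+o(1))/N$. Replacing the weights by $1/N$ leaves the cocycles unchanged, and changes the norms in \eqref{e:minmax} by factors $1+o(1)$. With these equal weights, the square of the norm \eqref{e:norm} is $\rho^{-Qj}N^{-j-1}$ times the sum of $c^2$ over the $j$-simplices.

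The unweighted up persistent Laplacian is a Schur complement \cite{MWW}. That is, its quadratic form at a cochain on the smaller complex is the least value of $\sum(\delta c)^2$ over all extensions $c$ to the larger complex. Its kernel therefore consists of the restrictions of cocycles, and its positive eigenvalues are given by \eqref{e:minmax} with unweighted sums in place of the norms. Hence
$$
 \wt\la_i(X)=(1+o(1))\,\frac{\eta_i}{N\rho^Q},
$$
and the claim follows from the first part of the theorem.
\end{proof}

\end{document}
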